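\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[text={6.5in,9.0in},centering]{geometry}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Norm}[1]{\left\|#1\right\|}

\title{Equilibrium fluctuations of Newtonian Coulomb and Riesz gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

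\begin{document}
\maketitle

\begin{abstract}
  We consider classical particles that obey Newton's equations with a repulsive potential of order
  $|x|^{-s}$ (logarithmic if $s=0$) and start from thermal equilibrium at a fixed density and
  temperature. For $d-2\le s<d-1$ in dimensions $d\ge2$, and for $0\le s<1$ in dimension one, we
  prove that the large-scale momentum fluctuations converge to a stationary Gaussian solution of a
  fractional wave equation. For the Coulomb gas, the limit is the undamped Langmuir oscillation.
  The result holds at every temperature and uniformly in the volume. It requires no noise, no weak
  coupling, and no assumption of ergodicity or decay of correlations.

  \bigskip
  \noindent{\it Keywords.} Equilibrium fluctuations; Hamiltonian dynamics; One-component plasma;
  Riesz gas; Langmuir oscillation; Central limit theorem.
\end{abstract}

\section{Introduction}

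Let $L\ge7$ be an integer, and let $N=L^d$ particles move on the torus $\Lambda=(\R/L\Z)^d$ according
to Newton's equations
\begin{equation}\label{E:Newton}
  \dot x_j=v_j,\qquad \dot v_j=F_j:=-\sum_{l\ne j}\nabla g(x_j-x_l),\qquad 1\le j\le N.
\end{equation}
The interaction is the periodic {\it Riesz potential} with a neutralizing background,
\begin{equation}\label{E:g}
  g(x)=\frac1N\sum_{q\in\Lambda^*\setminus\{0\}}|q|^{-2\alpha}e^{\ii q\cdot x},\qquad
  \Lambda^*=\frac{2\pi}{L}\Z^d,\qquad s:=d-2\alpha.
\end{equation}
It is smooth away from the origin. Near the origin it differs by a smooth function from a positive
multiple of $|x|^{-s}$, or of $-\log|x|$ if $s=0$. The value $\alpha=1$ gives the Coulomb gas, also
called the {\it one-component plasma}. We assume throughout that
\begin{equation}\label{E:Range}
  d\ge2\ \text{ and }\ \tfrac12<\alpha\le1,\qquad\text{or}\qquad d=1\ \text{ and }\ 0<\alpha\le\tfrac12.
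\end{equation}
Conservation of energy rules out collisions, so \eqref{E:Newton} has a global flow. The initial data
are drawn from the {\it Gibbs measure} at an inverse temperature $\beta>0$,
\begin{equation}\label{E:Gibbs}
  \PP(\ud x\,\ud v)\propto\exp\Big(-\frac\beta2\sum_j|v_j|^2-\beta V(x)\Big)\ud x\,\ud v,\qquad
  V(x)=\sum_{j<l}g(x_j-x_l),
\end{equation}
which is invariant under the flow and under translations. The initial data are the only source of
randomness. The density equals one, and other densities reduce to this one by scaling.

To observe the gas at a length $R\gg1$, let $\cD$ be the space of real Schwartz vector fields $f$ on
$\R^d$ whose Fourier transform $\hat f(\xi)=\int f(x)e^{-\ii\xi\cdot x}\ud x$ has compact support in
$\R^d\setminus\{0\}$. Put $f_R(x)=\sum_{n\in\Z^d}f((x+Ln)/R)$. The {\it momentum fluctuation field} is
\begin{equation}\label{E:Y}
  Y^R_t(f)=R^{-d/2}\sum_{j}f_R\big(x_j(\tau t)\big)\cdot v_j(\tau t),\qquad \tau:=R^{1-\alpha}.
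\end{equation}

The {\it equilibrium fluctuation problem} asks one to deduce from Newton's equations that such fields
converge to Gaussian processes governed by the linearized macroscopic equations; see Spohn
\cite[Part I, Chapter 7]{Spohn}. At fixed density and coupling it has been solved for exactly
solvable models, such as hard rods \cite{BW}, and for dynamics with added noise \cite{OX}. Other
results let the interaction vanish, either in the mean-field limit with smooth forces \cite{BH} or in
the low-density limit \cite{BGSS}. For Coulomb and Riesz forces, Duerinckx and Serfaty
\cite[Appendix]{Serfaty20} proved a law of large numbers for monokinetic data, which does not reach
the scale of the fluctuations.

For the plasma, the expected answer is Langmuir's oscillation: the longitudinal current should
oscillate at the plasma frequency without damping, however strong the coupling. Hansen, McDonald and
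Pollock \cite{HMP} studied this mode by frequency-moment sum rules and by simulation. Jancovici,
Lebowitz and Martin \cite{JLM} derived the corresponding time correlations from the BBGKY hierarchy
under assumptions on the decay of correlations; see also \cite{Martin}. Morchio and Strocchi \cite{MS}
used the fourth frequency moment to treat quantum jellium, again under hypotheses on the correlation
functions. Such hypotheses are unproved at general temperature, where the gas is expected to undergo
a freezing transition. Our main result needs none of them.

We let $R\to\infty$ with either $L=R$ or $L/R\to\infty$. Let $\mathfrak m$ be the counting measure on
$2\pi\Z^d$ in the first case and $(2\pi)^{-d}\ud\xi$ in the second. Write
$\langle f,h\rangle=\int\overline{\hat f}\cdot\hat h\,\ud\mathfrak m$ and $\Pi_\xi=\xi\xi^T/|\xi|^2$,
and let $\mathcal C_t$ be the Fourier multiplier with symbol
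$\cos(t|\xi|^{1-\alpha})\Pi_\xi+I-\Pi_\xi$.

\begin{theorem}\label{T:Main}
  Assume \eqref{E:Range}, and fix any $\beta>0$ and $T>0$.
  \begin{enumerate}[(a)]
    \item (Momentum) For $f_1,\dots,f_n\in\cD$, the process $(Y^R_t(f_1),\dots,Y^R_t(f_n))$ converges
      in law in $C([0,T];\R^n)$. The limit $Y$ is the centered stationary Gaussian process with
      \begin{equation}\label{E:Cov}
        \E\big[Y_t(f)Y_{t'}(h)\big]=\beta^{-1}\langle f,\mathcal C_{t-t'}h\rangle.
      \end{equation}
      In particular, $Y$ solves $\partial_t^2Y=\nabla(-\Delta)^{-\alpha}\operatorname{div}Y$.
    \item (Density) Let $\varphi$ be a real Schwartz function with $\nabla\varphi\in\cD$. Jointly
      with the convergence in (a),
      \[
        R^{\alpha-d/2}\sum_j\Big[\varphi_R\big(x_j(\tau t)\big)-\varphi_R\big(x_j(0)\big)\Big]
        \ \Longrightarrow\ \int_0^tY_{t'}(\nabla\varphi)\,\ud t'\qquad\text{in }C([0,T]).
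      \]
      The limit has variance
      $2\beta^{-1}\int|\xi|^{2\alpha}\big(1-\cos(t|\xi|^{1-\alpha})\big)|\hat\varphi|^2\,\ud\mathfrak m$.
  \end{enumerate}
\end{theorem}

The proof is given in Section \ref{S:Main}.

\begin{remark}[Order of limits]\label{R:Limits}
  The ratio $L/R$ may grow arbitrarily fast, so the thermodynamic limit may be taken first. No
  infinite-volume dynamics has to be constructed. When $\alpha<1$, the microscopic time $\tau t$
  diverges with $R$.
\end{remark}

\begin{remark}[Static fluctuations]\label{R:Static}
  A central limit theorem for the density at a {\it fixed} time is known for circular log and Riesz
  gases \cite{Johansson,Boursier} and for the planar Coulomb gas \cite{LS,BBNY}. In those cases one
  could also identify the frequency by combining the static variance with the classical sum rules.
  In higher dimensions, the static theorem of \cite{Serfaty23} is conditional on the absence of a
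  phase transition. We neither use nor prove a static theorem for the density, which is why part (b)
  concerns increments. Corollary \ref{C:Long}(c) identifies the part that is left undetermined.
\end{remark}

\begin{example}\label{Eg:Egs}
  (1) For $d=3$ and $\alpha=1$, we have $g(x)\sim(4\pi|x|)^{-1}$. The longitudinal part of $Y$
  oscillates at frequency one, which is the plasma frequency in these units, and the transverse part
  is constant in time. The same holds for the Coulomb gas in every dimension $d\ge2$. (2) For $d=1$
  and $\alpha=1/2$, we have $g(x)=-\pi^{-1}\log|2\sin(\pi x/L)|$, and the positions form the circular
  ensemble with parameter $\beta/\pi$. The limit solves the deep-water wave equation
  $\partial_t^2Y=-|\partial_x|Y$ on the time scale $\sqrt R$.
\end{example}

Theorem \ref{T:Main} rests on moment bounds for individual Fourier modes, which we state next. For
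$k\in\Lambda^*$, set
\[
  \rho_k=N^{-1/2}\sum_je^{-\ii k\cdot x_j},\qquad J_k=N^{-1/2}\sum_jv_je^{-\ii k\cdot x_j},\qquad
  \omega_k=|k|^{1-\alpha}.
\]
Let $\cL$ denote the time derivative along \eqref{E:Newton}. We split $\cL J_k=A_k+B_k$, where $B_k=0$
if $d\ge2$, and
\begin{equation}\label{E:B}
  B_k=-\ii k\Big(1-\frac s2\Big)N^{-1/2}\sum_j\big(v_j^2-\beta^{-1}\big)e^{-\ii kx_j}\qquad\text{if }d=1.
\end{equation}
The errors are measured by the exponents
\begin{equation}\label{E:gamma}
  \gamma=\begin{cases}\alpha,&d\ge2,\\ 1,&d=1,\end{cases}\qquad\quad \kappa=\gamma+\alpha-1.
\end{equation}
Condition \eqref{E:Range} gives $\kappa>0$. We write $\Norm{\cdot}_m$ for the norm of $L^m(\PP)$ and
$\Norm{\cdot}=\Norm{\cdot}_2$. The $m$-point correlation function of the positions is $\varrho_m$, and
$|x|$ is the distance to the origin on $\Lambda$. Constants may depend on $d,\alpha,\beta$ and on the
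auxiliary parameters $m,\varepsilon$, but never on $L$, $k$ or $t$.

\begin{theorem}[Moment bounds, uniform in the volume]\label{T:Mom}
  Assume \eqref{E:Range} and let $\beta>0$.
  \begin{enumerate}[(a)]
    \item There is $c_0>0$ such that, with $U(x)=c_0\int_{|x|\wedge1}^1r^{-s-1}\ud r$, for every $m\ge2$,
      \begin{equation}\label{E:Corr}
        \varrho_m(y_1,\dots,y_m)\le C\prod_{j<l}e^{-\beta U(y_j-y_l)}.
      \end{equation}
    \item The density modes satisfy
      \begin{equation}\label{E:Energy}
        \frac1N\sum_{0<|q|\le3}|q|^{-2\alpha}\Norm{\rho_q}^2\le C.
      \end{equation}
    \item For every $\varepsilon>0$ and every $k\in\Lambda^*$ with $0<|k|\le1$,
      \begin{equation}\label{E:Osc}
        \cL A_k=-\omega_k^2\,\Pi_kJ_k+r_k,\qquad\text{where}\quad
        \Norm{r_k}\le C\omega_k|k|^{\gamma-\varepsilon}.
      \end{equation}
      Moreover,
      \begin{equation}\label{E:AB}
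        \Norm{A_k}\le C\omega_k,\qquad \Norm{B_k}+\Norm{A_k-\E[A_k\mid x]}\le C|k|.
      \end{equation}
  \end{enumerate}
\end{theorem}

\begin{remark}[Why no mixing is needed]\label{R:Idea}
  The error in the momentum equation is the divergence of a stress, and the variance of that stress
  depends on long-range correlations of the positions. After one more time derivative, the error is
  odd in the velocities. Since these are independent, its variance is an expectation for one tagged
  particle. This is the mechanism of the fourth-moment sum rule in \cite{HMP,MS}. What remains is to
  bound that expectation without hypotheses on the Gibbs state, and, when $d=1$, to cancel its
  leading term by means of \eqref{E:B}. Part (a) of Theorem \ref{T:Mom} adapts Thoma's isotropic
  averaging method for Coulomb gases \cite{Thoma24,Thoma25}. Part (b) is a standard energy bound.
\end{remark}

These bounds control the dynamics over a diverging number of periods. Write $O(t)$ for an observable
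$O$ evaluated along the flow, and set
\[
  u_k=\frac{k\cdot J_k}{|k|},\qquad a_k=\frac{k\cdot A_k}{|k|\,\omega_k},\qquad D_k=|k|^{-\alpha}\rho_k.
\]

\begin{corollary}[Long times]\label{C:Long}
  Under the assumptions of Theorem \ref{T:Mom}(c), the following hold for all $t\in\R$.
  \begin{enumerate}[(a)]
    \item $\Norm{u_k(t)-u_k\cos(\omega_kt)-a_k\sin(\omega_kt)}\le C|t|\,|k|^{\gamma-\varepsilon}$.
      Consequently,
      \[
        \big|\E\big[u_k(t)\overline{u_k}\big]-\beta^{-1}\cos(\omega_kt)\big|\le C|t|\,|k|^{\gamma-\varepsilon}.
      \]
    \item $\Norm{(I-\Pi_k)(J_k(t)-J_k)}\le C|t|\,|k|^{1/2-\varepsilon}$.
    \item $\Norm{(D_k-\ii a_k)(t)-(D_k-\ii a_k)}\le C|t|\,|k|^{\gamma-\varepsilon}$, and
      \[
        \Big|\Norm{D_k-\ii a_k}^2-\big(\Norm{D_k}^2-\beta^{-1}\big)\Big|\le C|k|^{\kappa-\varepsilon}.
      \]
  \end{enumerate}
\end{corollary}

Thus the oscillation persists for almost $|k|^{-\kappa}$ periods. The density mode $D_k$ is the sum of
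an oscillating part $\ii a_k$ and a part that is frozen on this time scale. The frozen part vanishes as
$k\to0$ exactly when the Stillinger--Lovett relation $\beta|k|^{-2\alpha}\E|\rho_k|^2\to1$ holds.
\medskip

We leave two questions open. (1) Does Theorem \ref{T:Main} hold for $d\ge2$ and $d-1\le s<d$? Our error
exponent $\kappa$ vanishes at $s=d-1$, which is the case of a planar layer of charges with the
potential $1/|x|$. (2) Does the Stillinger--Lovett relation hold at every temperature in dimension
three? \medskip

Section \ref{S:Moment} contains the proofs of Theorem \ref{T:Mom} and Corollary \ref{C:Long}. Section
\ref{S:Main} deduces Theorem \ref{T:Main} from them.

\section{Moment bounds uniform in the volume}\label{S:Moment}

Let $\mu=\sum_j\delta_{x_j}$. For a function or distribution $K$ on $\Lambda$, we write
$\hat K(q)=\int_\Lambda Ke^{-\ii q\cdot x}\ud x$, so that $K=N^{-1}\sum_q\hat K(q)e^{\ii q\cdot x}$.
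Translation invariance gives $\varrho_1=1$ and $\E[\rho_q\overline{\rho_{q'}}]=0$ for $q\ne q'$. If an
observable $O$ is $C^1$ along trajectories and both $O$ and $\cL O$ are integrable, then the invariance
of $\PP$ under the flow gives
\begin{equation}\label{E:Stat}
  \E[\cL O]=0.
\end{equation}

Let $P_t$ be the probability density on $\R^d$ with Fourier transform $e^{-t|\xi|^{2\alpha}}$. Since
$\alpha\le1$, it is a mixture of centered Gaussians. It is bounded, positive and radially
decreasing, and $P_t(x)=t^{-d/(2\alpha)}P_1(t^{-1/(2\alpha)}x)$. Let $p_t$ be its periodization. A
comparison of Fourier coefficients shows that, away from the origin,
\begin{equation}\label{E:Super}
  g-g*p_t=w_t-\frac tN,\qquad\text{where}\quad w_t:=\int_0^tp_{t'}\,\ud t'\ge0.
\end{equation}
Let $c_0$ be $2\alpha$ times the value of $P_1$ on the unit sphere. For $|x|\le1$, scaling yields
\begin{equation}\label{E:wU}
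  w_2(x)\ge\int_{|x|^{2\alpha}}^1P_t(x)\,\ud t\ge c_0\int_{|x|}^1r^{-s-1}\ud r=U(x).
\end{equation}
On the unit ball, $e^{-\beta U(x)}\le|x|^{c_0\beta}$. If $s>0$, then $e^{-\beta U}$ vanishes at the
origin faster than any power.

\subsection{Correlation functions -- Proof of part (a) of Theorem \ref{T:Mom}}\label{SS:Corr}

\begin{proof}[Proof of Theorem \ref{T:Mom}(a)]
  We may assume that $2\le m\le N$. Fix $y=(y_1,\dots,y_m)$ and the positions $x'$ of the other
  particles. Displace the $y_j$ independently, each with density $p_1$. By \eqref{E:Super} and
  \eqref{E:wU},
  \begin{align*}
    \int V(z,x')\prod_jp_1(y_j-z_j)\,\ud z
    &\le V(y,x')+\frac{m(N-m)}N+\frac{m(m-1)}N-\sum_{j<l}w_2(y_j-y_l)\\
    &\le V(y,x')+2m-\sum_{j<l}U(y_j-y_l).
  \end{align*}
  We apply Jensen's inequality to $e^{-\beta V}$ and integrate over $x'$ to obtain
  \[
    \varrho_m(y)\le e^{2\beta m}\prod_{j<l}e^{-\beta U(y_j-y_l)}\int\varrho_m(z)\prod_jp_1(y_j-z_j)\,\ud z.
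  \]
  The last integral is at most $\E\prod_j(p_1*\mu)(y_j)$. By H\"older's inequality and translation
  invariance,
  \begin{equation}\label{E:Iso}
    \varrho_m(y)\le e^{2\beta m}\,\mathcal N^m\prod_{j<l}e^{-\beta U(y_j-y_l)},\qquad
    \mathcal N:=\Norm{(p_1*\mu)(0)}_m<\infty.
  \end{equation}

  It remains to bound $\mathcal N$. Let $Q_\delta$ be the ball of radius $\delta\le1/4$ about the
  origin. For $\psi\ge0$, put $\psi^\sharp(z)=\sup_{|y-z|\le1}\psi(y)$. Then $\psi(x)$ is at most the
  average of $\psi^\sharp$ over $x+Q_\delta$. Hence, by Minkowski's inequality,
  \begin{equation}\label{E:Cover}
    \Norm{(\psi*\mu)(0)}_m\le|Q_\delta|^{-1}\|\psi^\sharp\|_{L^1(\Lambda)}\Norm{\mu(Q_\delta)}_m.
  \end{equation}
  As $P_1$ is bounded, radially decreasing and integrable, $\|p_1^\sharp\|_{L^1(\Lambda)}\le C_0$
  uniformly in $L$. Every integer $n\ge0$ satisfies $n\le m+[n(n-1)\cdots(n-m+1)]^{1/m}$, and the
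  $m$-th factorial moment of $\mu(Q_\delta)$ is $\int_{Q_\delta^m}\varrho_m$. Thus \eqref{E:Iso} gives
  \[
    \Norm{\mu(Q_\delta)}_m\le m+|Q_\delta|\,e^{2\beta}(2\delta)^{c_0\beta(m-1)/2}\,\mathcal N.
  \]
  Together with \eqref{E:Cover}, this shows that
  \[
    \mathcal N\le C_0m|Q_\delta|^{-1}+C_0e^{2\beta}(2\delta)^{c_0\beta(m-1)/2}\,\mathcal N.
  \]
  Choose $\delta$, independently of $L$, so that the last coefficient of $\mathcal N$ is at most $1/2$.
  Then $\mathcal N\le C$, and \eqref{E:Corr} follows from \eqref{E:Iso}.
\end{proof}

By \eqref{E:Corr}, all moments of $\mu(Q_{1/4})$ are bounded uniformly in $L$. In view of
\eqref{E:Cover}, the same is true of $(|\psi|*\mu)(0)$ whenever $\psi$ is the periodization of a fixed
Schwartz function.

\subsection{The energy bound -- Proof of part (b) of Theorem \ref{T:Mom}}\label{SS:Energy}

\begin{proof}[Proof of Theorem \ref{T:Mom}(b)]
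  Let $G=g*p_1$. By \eqref{E:Super}, $g\ge G-1/N$, and so
  \begin{equation}\label{E:Vlower}
    V\ge\frac12\sum_{q\ne0}|q|^{-2\alpha}e^{-|q|^{2\alpha}}|\rho_q|^2-\frac N2G(0)-\frac N2.
  \end{equation}
  For an upper bound, divide $\Lambda$ into $N$ unit cubes. Assign the particles to the cubes by a
  uniformly random bijection, and place them independently and uniformly in their cubes. The entropy
  of this law relative to the uniform law on $\Lambda^N$ is $\log(N^N/N!)\le N$. Since $g$ has mean
  zero, the mean of $V$ under this law is $-\frac N2\int_Q\int_Qg(x-y)\,\ud x\,\ud y$, where $Q$ is a
  unit cube. For $|x|\le\sqrt d$, we have
  \[
    g(x)\ge G(x)-1\ge G(0)-1-\frac{d}{2N}\sum_{q\ne0}|q|^{2-2\alpha}e^{-|q|^{2\alpha}}\ge G(0)-C.
  \]
  The Gibbs variational principle and the nonnegativity of relative entropy therefore give
  $\E V\le-\frac N2G(0)+CN$. Taking expectations in \eqref{E:Vlower} proves \eqref{E:Energy}.
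\end{proof}

\subsection{A commutator lemma}\label{SS:Comm}

Fix $k\in\Lambda^*$ with $0<|k|\le1$, and define the matrix-valued kernel
\begin{equation}\label{E:K}
  K(x)=\begin{cases}
    \big(1-e^{\ii k\cdot x}\big)\nabla^2g(x),&d\ge2,\\[0.3em]
    \big(1-e^{\ii kx}\big)g''(x)-\ii k(1+s)g'(x),&d=1.
  \end{cases}
\end{equation}
The next lemma compares its sum over the particles with the mean-field value. Estimates of such
commutators by the energy are central to the modulated energy method \cite{Serfaty20}. Here we need a
second moment at the position of a particle.

\begin{lemma}\label{L:Comm}
  Let $W_j=\sum_{l\ne j}K(x_j-x_l)-\omega_k^2\Pi_k$ and $\theta=\omega_k|k|^\gamma$. For every
  $\varepsilon>0$,
  \[
    \Norm{W_j}\le C\theta|k|^{-\varepsilon}.
  \]
\end{lemma}

\begin{proof}
  Note that $\theta=|k|$ if $d\ge2$ and $\theta=|k|^{2-\alpha}$ if $d=1$. Put $\nu=1$ in the first case
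  and $\nu=2$ in the second, so that $|k|^\nu\le\theta$. By exchangeability, $\Norm{W_j}$ does not
  depend on $j$. \medskip

  \noindent{\bf Step 1.} We first split the kernel. Let $M(\xi)=\xi\xi^T|\xi|^{-2\alpha}$ and $M(0)=0$.
  When $d=1$, we also set $M'(0)=0$. Viewed as a distribution, $K$ has the Fourier coefficients
  \[
    \hat K(q)=\begin{cases}M(q-k)-M(q),&d\ge2,\\ M(q-k)-M(q)+kM'(q),&d=1.\end{cases}
  \]
  We use this formula for all $q\in\R^d$. In particular, $\hat K(0)=\omega_k^2\Pi_k$. Taylor's formula
  for $|q|\ge2|k|$, and a termwise bound for $|q|\le2|k|$, give
  $|\hat K(q)|\le C|k|^\nu(|q|\vee|k|)^{2-2\alpha-\nu}$. Hence
  \begin{equation}\label{E:Symbol}
    |\hat K(q)|\le C\theta\,(|q|\vee|k|)^{-\alpha}\qquad\text{for }|q|\le3.
  \end{equation}
  Fix a smooth radial function $\chi$ with values in $[0,1]$, equal to $1$ for $|\xi|\le2$ and to $0$
  for $|\xi|\ge3$. Write $K=K_0+K_1$, with $\hat K_0=\chi\hat K$ and $\hat K_1=(1-\chi)\hat K$. Away
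  from the origin, this is an identity between smooth functions. Separating the zero mode of $K_0$,
  we find that
  \begin{equation}\label{E:Split}
    W_j=\sum_{l\ne j}K_1(x_j-x_l)-K_0(0)+\cE(x_j),\qquad
    \cE(x):=N^{-1/2}\sum_{q\ne0}\chi(q)\hat K(q)\rho_qe^{\ii q\cdot x}.
  \end{equation}
  Since $\alpha<d$ and $|k|\ge2\pi/L$, the bound \eqref{E:Symbol} gives $|K_0(0)|\le C\theta$. \medskip

  \noindent{\bf Step 2.} We next bound the sum involving $K_1$. Let $\sigma=s+1$ if $d\ge2$, and
  $\sigma=\max(s,1/4)$ if $d=1$. By \eqref{E:Range}, $0<\sigma<d$. The function $\hat K_1$ vanishes for
  $|\xi|\le2$. By Taylor's formula, for each multi-index $n$,
  \[
    |\partial^n\hat K_1(\xi)|\le C_n|k|^\nu|\xi|^{2-2\alpha-\nu-|n|}\le C_n|k|^\nu|\xi|^{\sigma-d-|n|}.
  \]
  The inverse Fourier transform of a symbol of order $\sigma-d$ is $O(|x|^{-\sigma})$ near the origin
  and decays rapidly at infinity, with constants controlled by the $C_n$
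  \cite[Chapter VI, Section 4]{Stein}. By Poisson summation, $|K_1|\le C\theta\,b$, where $b$ is the
  periodization of $|x|^{-\sigma}(1+|x|)^{-d-1}$. Expanding the square and using \eqref{E:Corr} with
  $m=2,3$, we obtain
  \[
    \E\Big|\sum_{l\ne1}K_1(x_1-x_l)\Big|^2
    \le C\theta^2\bigg[\int_\Lambda b^2e^{-\beta U}+\Big(\int_\Lambda b\Big)^2\bigg]\le C\theta^2.
  \]
  To see that the first integral is bounded, we only need to examine the origin. For $s>0$, the
  weight vanishes there to infinite order. For $s=0$, either $d=2$ and the integrand is
  $O(|x|^{-2+c_0\beta})$, or $d=1$ and it is $O(|x|^{-1/2})$. \medskip

  \noindent{\bf Step 3.} We now estimate $\cE$ at a fixed point. Orthogonality of the $\rho_q$,
  \eqref{E:Symbol} and \eqref{E:Energy} give
  \begin{equation}\label{E:E2}
    \Norm{\cE(0)}^2\le\frac{C\theta^2}N\sum_{0<|q|\le3}|q|^{-2\alpha}\Norm{\rho_q}^2\le C\theta^2.
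  \end{equation}
  We also need a crude bound on a higher moment. Let $\tilde\chi(\xi)=\chi(\xi/2)$, and let $\psi$ be
  the function on $\Lambda$ with Fourier coefficients $\tilde\chi(q)$. Then $\cE$ is obtained from
  $\psi*\mu$ by applying the multiplier $\chi\hat K$ and removing the mean.

  The functions $\chi$, $\tilde\chi M$ and, for $d=1$, $\tilde\chi M'$ satisfy Mikhlin's condition
  $|\partial^nh(\xi)|\le C_n|\xi|^{-|n|}$, because $M$ and $M'$ are homogeneous of nonnegative degree in
  these cases. By Mikhlin's theorem and transference \cite[Theorems 6.2.7 and 4.3.7]{Grafakos}, they
  are bounded multipliers on $L^4(\Lambda)$, uniformly in $L$. The value assigned at the origin only
  adds a bounded multiple of the mean. Shifting a multiplier by $k\in\Lambda^*$ preserves its norm,
  and $\chi(q)M(q-k)=\chi(q)(\tilde\chi M)(q-k)$. It follows that
  $\int_\Lambda|\cE|^4\le C\int_\Lambda|\psi*\mu|^4$. Put $n=|\psi|*\mu$. Taking expectations and using
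  the observation at the end of Section \ref{SS:Corr}, we get
  \begin{equation}\label{E:E4}
    \Norm{\cE(0)}_4\le C\Norm{n(0)}_4\le C.
  \end{equation}

  \noindent{\bf Step 4.} Finally, we pass from a fixed point to a particle by truncating the local
  density. Since $\cE=\psi*\cE$, we have $|\cE|^2\le C\,|\psi|*|\cE|^2$, and so
  \[
    \Norm{\cE(x_1)}^2=\frac1N\E\sum_j|\cE(x_j)|^2\le\frac CN\E\int_\Lambda n|\cE|^2
    =C\,\E\big[n(0)|\cE(0)|^2\big].
  \]
  Split this expectation according to whether $n(0)\le\lambda$. All moments of $n(0)$ are bounded, so
  \eqref{E:E2} and \eqref{E:E4} yield, for every $m\ge1$,
  \[
    \E\big[n(0)|\cE(0)|^2\big]
    \le\lambda\Norm{\cE(0)}^2+\Norm{n(0)\mathbf 1_{\{n(0)>\lambda\}}}\Norm{\cE(0)}_4^2
    \le C\big(\lambda\theta^2+\lambda^{-m}\big).
  \]
  Take $\lambda=|k|^{-2\varepsilon}$ and $m\ge2/\varepsilon$. Then $\lambda^{-m}\le|k|^4\le\theta^2$, so
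  $\Norm{\cE(x_1)}\le C\theta|k|^{-\varepsilon}$. All three terms in \eqref{E:Split} are now bounded as
  claimed.
\end{proof}

\subsection{The approximate oscillator -- Proof of part (c) of Theorem \ref{T:Mom}}\label{SS:Osc}

\begin{proof}[Proof of Theorem \ref{T:Mom}(c)]
  Write $e_j=e^{-\ii k\cdot x_j}$. \medskip

  \noindent{\bf Step 1.} We compute $r_k$. From \eqref{E:Newton},
  \begin{equation}\label{E:LJ}
    \cL J_k=N^{-1/2}\sum_je_j\big[F_j-\ii(k\cdot v_j)v_j\big].
  \end{equation}
  Since $\cL F_j=-\sum_{l\ne j}\nabla^2g(x_j-x_l)(v_j-v_l)$ and $\nabla^2g$ is even,
  \[
    \sum_je_j\cL F_j=-\sum_je_j\sum_{l\ne j}\big(1-e^{\ii k\cdot(x_j-x_l)}\big)\nabla^2g(x_j-x_l)\,v_j.
  \]
  A second differentiation therefore gives
  \begin{align*}
    \cL^2J_k=-N^{-1/2}\sum_je_j\Big[&\sum_{l\ne j}\big(1-e^{\ii k\cdot(x_j-x_l)}\big)\nabla^2g(x_j-x_l)\,v_j\\
    &+2\ii(k\cdot v_j)F_j+\ii(k\cdot F_j)v_j+(k\cdot v_j)^2v_j\Big].
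  \end{align*}
  When $d=1$, we subtract
  \[
    \cL B_k=-N^{-1/2}\sum_je_j\Big[(2-s)\,\ii kv_jF_j+\Big(1-\frac s2\Big)k^2v_j\big(v_j^2-\beta^{-1}\big)\Big].
  \]
  The remaining force term $(1+s)\ii kv_jF_j$ accounts for the second term in \eqref{E:K}. In all
  dimensions, we arrive at $r_k=-N^{-1/2}\sum_je_j\zeta_j$, where
  \[
    \zeta_j=\begin{cases}
      W_jv_j+2\ii(k\cdot v_j)F_j+\ii(k\cdot F_j)v_j+(k\cdot v_j)^2v_j,&d\ge2,\\[0.3em]
      W_jv_j+k^2v_j^3-(1-s/2)k^2v_j(v_j^2-\beta^{-1}),&d=1.
    \end{cases}
  \]

  \noindent{\bf Step 2.} We show that $\Norm{F_1}\le C$ when $d\ge2$. Since $F_1=-\nabla_{x_1}V$,
  integration by parts in $x_1$ gives
  \[
    \beta\Norm{F_1}^2=\int_{\Lambda\setminus\{0\}}\Delta g(x)\,\varrho_2(0,x)\,\ud x.
  \]
  The boundary term on a sphere of radius $r$ about another particle is of order
  $r^{2\alpha-2}\sup_{|x|=r}e^{-\beta g(x)}$, which tends to zero. If $\alpha=1$, then $\Delta g=1/N$
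  away from the origin. If $\alpha<1$, then $s>0$, and away from the origin $\Delta g$ is the
  periodization of a multiple of $|x|^{-s-2}$, with $s+2>d$. In both cases \eqref{E:Corr} bounds the
  integral uniformly in $L$. \medskip

  \noindent{\bf Step 3.} Given the positions, $\zeta_j$ is an odd polynomial in $v_j$ alone. Thus the
  $\zeta_j$ are conditionally independent and centered, and $\Norm{r_k}=\Norm{\zeta_1}$. By Lemma
  \ref{L:Comm} and Step 2,
  \[
    \Norm{r_k}\le C\big(\theta|k|^{-\varepsilon}+|k|\mathbf 1_{\{d\ge2\}}+|k|^2\big)\le C\theta|k|^{-\varepsilon},
  \]
  which is \eqref{E:Osc}. The same conditional independence, applied to \eqref{E:B} and \eqref{E:LJ},
  gives the second bound in \eqref{E:AB}.

  For fixed $N$, the sum $\sum_je_jF_j=-\sum_{j<l}(e_j-e_l)\nabla g(x_j-x_l)$ is bounded by a multiple
  of $\sum_{j<l}(1+|x_j-x_l|^{-s})$. Hence $A_k\in L^2(\PP)$. Let $\Pi$ be any orthogonal projection of
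  $\R^d$. Applying \eqref{E:Stat} to $\overline{J_k}\cdot\Pi A_k$, we obtain
  \begin{equation}\label{E:Anorm}
    \Norm{\Pi A_k}^2=\omega_k^2\,\E\big[\overline{J_k}\cdot\Pi\,\Pi_kJ_k\big]
    -\E\big[\overline{J_k}\cdot\Pi r_k\big]-\E\big[\overline{B_k}\cdot\Pi A_k\big].
  \end{equation}
  Each component of $J_k$ has second moment $\beta^{-1}$. Also $\Norm{B_k}\le C\omega_k$, and
  \eqref{E:Osc} with $\varepsilon=\kappa$ gives $\Norm{r_k}\le C\omega_k^2$. Taking $\Pi=I$ yields
  $\Norm{A_k}^2\le C\omega_k^2+C\omega_k\Norm{A_k}$, which proves the first bound in \eqref{E:AB}.
\end{proof}

\subsection{Long times -- Proof of Corollary \ref{C:Long}}\label{SS:Long}

\begin{proof}[Proof of Corollary \ref{C:Long}]
  Let $\hat k=k/|k|$. By Theorem \ref{T:Mom}(c),
  \begin{equation}\label{E:System}
    \cL u_k=\omega_ka_k+\hat k\cdot B_k,\qquad
    \cL a_k=-\omega_ku_k+\omega_k^{-1}\hat k\cdot r_k,\qquad
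    \cL D_k=-\ii\omega_ku_k.
  \end{equation}
  The terms involving $B_k$ and $r_k$ have norm at most $C|k|^{\gamma-\varepsilon}$ at every time, by
  stationarity. Without them, the pair $(u_k,a_k)$ evolves by a rotation. Duhamel's formula and
  Minkowski's inequality give the first bound in (a). The second follows because
  $\Norm{u_k}^2=\beta^{-1}$ and $\E[a_k\overline{u_k}]=0$; indeed, $a_k$ is even and $u_k$ is odd under
  $v\mapsto-v$.

  Part (b) is trivial for $d=1$. For $d\ge2$, we have $B_k=0$, and \eqref{E:Anorm} with $\Pi=I-\Pi_k$
  gives $\Norm{(I-\Pi_k)\cL J_k}^2\le C\Norm{r_k}\le C|k|^{1-2\varepsilon}$. Integrating in time proves
  (b).

  By \eqref{E:System}, $\cL(D_k-\ii a_k)=-\ii\omega_k^{-1}\hat k\cdot r_k$, which gives the first bound
  in (c). Next, \eqref{E:Anorm} with $\Pi=\Pi_k$ shows that
  $|\Norm{a_k}^2-\beta^{-1}|\le C|k|^{\kappa-\varepsilon}$. Since $\E[B_k\mid x]=0$, applying
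  \eqref{E:Stat} to $\overline{D_k}u_k$ gives $\E[\overline{D_k}a_k]=-\ii\beta^{-1}$. Therefore
  $\Norm{D_k-\ii a_k}^2=\Norm{D_k}^2+\Norm{a_k}^2-2\beta^{-1}$, and the second bound in (c) follows.
\end{proof}

\section{Proof of Theorem \ref{T:Main}}\label{S:Main}

\begin{proof}[Proof of Theorem \ref{T:Main}]
  In this section, constants may also depend on the test functions and on $T$. The symbol $o(1)$
  denotes a quantity that tends to zero in $L^2(\PP)$. Fix $0<\varepsilon<\kappa/2$. For a family
  $(O_k)$ of vector-valued observables and $f\in\cD$, put
  \[
    O[f]=\Big(\frac{R^d}N\Big)^{1/2}\sum_{k\in\Lambda^*}\hat f(-Rk)\cdot O_k.
  \]
  Only modes with $|k|$ comparable to $1/R$ occur in this sum. In each family that we use,
  $O_{-k}=\overline{O_k}$, and a translation of all particles by $z$ multiplies $O_k$ by
  $e^{-\ii k\cdot z}$. Thus $O[f]$ is real, distinct modes are orthogonal, and
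  \begin{equation}\label{E:Modes}
    \Norm{O[f]}\le C\max\big\{\Norm{O_k}:\ Rk\in\operatorname{supp}\hat f\,\big\}.
  \end{equation}
  By Poisson summation, $Y^R(f):=Y_0^R(f)=J[f]$. Define $Z^R(f)=\tau A[f]$. Let $\Omega$ and
  $\mathcal S_t$ be the multipliers with symbols $|\xi|^{1-\alpha}\Pi_\xi$ and
  $|\xi|^{\alpha-1}\sin(t|\xi|^{1-\alpha})\Pi_\xi$. These operators and $\mathcal C_t$ map $\cD$ into
  itself. \medskip

  \noindent{\bf Step 1.} We reduce the problem to time zero. Note that $\tau\omega_k=|Rk|^{1-\alpha}$.
  Theorem \ref{T:Mom}(c) and \eqref{E:Modes} give $\Norm{Z^R(f)}\le C$ and
  \begin{equation}\label{E:Scaled}
    \begin{gathered}
      \tau\cL Y^R(f)=Z^R(f)+o(1),\qquad \tau\cL Z^R(f)=-Y^R(\Omega^2f)+o(1),\\
      Z^R(f)=\E\big[Z^R(f)\mid x\big]+o(1).
    \end{gathered}
  \end{equation}
  The three errors are $O(R^{-\alpha})$, $O(R^{-\kappa+\varepsilon})$ and $O(R^{-\alpha})$,
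  respectively. Likewise, parts (a) and (b) of Corollary \ref{C:Long}, at time $\tau t$, give
  \begin{equation}\label{E:Reduce}
    Y_t^R(f)=Y^R(\mathcal C_tf)+Z^R(\mathcal S_tf)+o(1),\qquad 0\le t\le T.
  \end{equation}
  Here the longitudinal error is $O(R^{-\kappa+\varepsilon})$. The transverse error occurs only for
  $d\ge2$, and is $O(R^{-\kappa/2+\varepsilon})$. \medskip

  \noindent{\bf Step 2.} We identify the conditional law of the momentum. Given the positions,
  $(Y^R(f))_{f\in\cD}$ is a centered Gaussian family with covariance $\beta^{-1}\Gamma(f,h)$, where
  \[
    \Gamma(f,h)=R^{-d}\sum_j\phi(x_j),\qquad \phi:=f_R\cdot h_R.
  \]
  By Parseval's identity,
  $\E\Gamma(f,h)=(R^d/N)\sum_k\overline{\hat f(Rk)}\cdot\hat h(Rk)\to\langle f,h\rangle$. The
  coefficients $\hat\phi(q)$ are bounded by $CR^d$ and vanish for $|q|>C/R$. Hence \eqref{E:Energy}
  gives, for large $R$,
  \[
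    \operatorname{Var}\Gamma(f,h)=\frac{R^{-2d}}N\sum_{q\ne0}|\hat\phi(q)|^2\Norm{\rho_q}^2\le CR^{-2\alpha}.
  \]
  We conclude that
  \begin{equation}\label{E:LLN}
    \Gamma(f,h)=\langle f,h\rangle+o(1),\qquad \E\big[Y^R(f)^4\big]=3\beta^{-2}\,\E\big[\Gamma(f,f)^2\big]\le C.
  \end{equation}

  \noindent{\bf Step 3.} We show that $Z:=Z^R(h)$ is asymptotically Gaussian, by the
  characteristic-function form of Stein's method. Let $\tilde Z=\E[Z\mid x]$,
  $\Phi(z)=\E e^{\ii zZ}$ and $\sigma_h^2=\beta^{-1}\langle\Omega h,\Omega h\rangle$. Apply
  \eqref{E:Stat} to $Y^R(h)e^{\ii zZ}$ and use \eqref{E:Scaled}. Uniformly for bounded $z$,
  \[
    \E\big[Ze^{\ii zZ}\big]=\ii z\,\E\big[Y^R(h)\,Y^R(\Omega^2h)\,e^{\ii zZ}\big]+o(1).
  \]
  By the fourth-moment bound in \eqref{E:LLN}, we may replace $Z$ by $\tilde Z$ on the right-hand side.
  We then condition on the positions and use \eqref{E:LLN} again. This gives
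  \[
    \Phi'(z)=\ii\,\E\big[Ze^{\ii zZ}\big]=-z\sigma_h^2\,\Phi(z)+o(1),\qquad \Phi(0)=1,
  \]
  and so $\Phi(z)\to e^{-\sigma_h^2z^2/2}$. Conditioning on the positions once more, we obtain
  \begin{equation}\label{E:Joint}
    \E\,e^{\ii Y^R(f)+\ii Z^R(h)}=\E\Big[e^{-\Gamma(f,f)/(2\beta)}e^{\ii\tilde Z}\Big]+o(1)
    \longrightarrow\exp\Big(-\frac{\langle f,f\rangle+\langle\Omega h,\Omega h\rangle}{2\beta}\Big).
  \end{equation}

  \noindent{\bf Step 4.} We now prove (a) and (b). By \eqref{E:Reduce}, every finite linear combination
  of the variables $Y^R_t(f)$ has the form $Y^R(f')+Z^R(h')+o(1)$ with $f',h'\in\cD$. By
  \eqref{E:Joint}, the finite-dimensional distributions converge to those of a centered Gaussian
  process with covariance
  \[
    \beta^{-1}\big(\langle\mathcal C_tf,\mathcal C_{t'}h\rangle
    +\langle\Omega\mathcal S_tf,\Omega\mathcal S_{t'}h\rangle\big)
    =\beta^{-1}\langle f,\mathcal C_{t-t'}h\rangle.
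  \]
  By stationarity and \eqref{E:Scaled}, the expected squared $H^1(0,T)$-norm of $t\mapsto Y_t^R(f)$ is
  bounded. The compact embedding of $H^1(0,T)$ into $C([0,T])$ gives tightness. Finally,
  $\partial_t^2\mathcal C_t=-\Omega^2\mathcal C_t$, so \eqref{E:Cov} implies that
  $\partial_t^2Y_t(f)=-Y_t(\Omega^2f)$. This is the wave equation in (a).

  The process in (b) is exactly $\int_0^tY^R_{t'}(\nabla\varphi)\,\ud t'$. Its convergence follows from
  (a) and the continuous mapping theorem, and its limiting variance is obtained by integrating
  \eqref{E:Cov} in both times.
\end{proof}

\end{document}
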